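\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,bbm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\Lp}{\textup{L}}
\newcommand{\Hs}{\textup{H}}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\one}{\mathbbm{1}}

\numberwithin{equation}{section}

\title[Pinned full-dimensional simplices]{Pinned full-dimensional simplices in sets of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Bourgain's pinned density theorem to simplices with $d+1$ vertices in $\R^d$, $d\geq3$, whose edges at the pin are not mutually orthogonal, and we show that the associated multiple ergodic averages converge almost everywhere.
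Both results come from a new multilinear smoothing inequality for averages over the rotations of a basis of $\R^d$. This inequality holds exactly when the basis is not orthogonal.
\end{abstract}

\maketitle

\section{Introduction}

This paper uses a multilinear smoothing inequality to find pinned point configurations in dense subsets of Euclidean space. The plan is taken from Christ, Durcik, Kova\v{c}, and Roos \cite{CDKR}. They obtained a pointwise ergodic theorem by converting such an inequality into power decay for coboundaries, summing over lacunary scales, and applying a maximal inequality.

Let $z_1,\ldots,z_k\in\R^d$ be linearly independent and put $\Delta:=\{0,z_1,\ldots,z_k\}$. A copy of $r\Delta$ \emph{pinned at} $x$ is a set $x+rU\Delta$ with $U\in\SO(d)$. Such copies are counted by the averages
\begin{equation}\label{eq:averages}
\mathcal{A}_r(f_1,\ldots,f_k)(x):=\int_{\SO(d)}\prod_{j=1}^k f_j(x+rUz_j)\dd U .
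\end{equation}
The \emph{upper Banach density} of a Borel set $A\subseteq\R^d$ is
\[ \overline{\delta}(A):=\limsup_{L\to\infty}\sup_{x\in\R^d}L^{-d}\,|A\cap(x+[0,L]^d)| . \]
We work under the following hypothesis:
\begin{equation}\label{eq:hyp}
\text{$d\geq3$ and, if $k=d$, the vectors $z_1,\ldots,z_d$ are not mutually orthogonal.}
\end{equation}
A full-dimensional simplex has at most one vertex with mutually orthogonal edges, so \eqref{eq:hyp} rules out at most one choice of the pinned vertex.

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp}. Let $A\subseteq\R^d$ be a Borel set with $\overline{\delta}(A)>0$ and let $\varepsilon>0$. There is a number $r_0>0$ such that for every $r_1\geq r_0$ some point $x\in A$ satisfies
\[ \big|\mathcal{A}_r(\one_A,\ldots,\one_A)(x)-\overline{\delta}(A)^k\big|<\varepsilon\quad\text{for all }r\in[r_0,r_1]. \]
In particular, when $\varepsilon\leq\overline{\delta}(A)^k$, the set $A$ contains a copy of $r\Delta$ pinned at $x$ for every $r\in[r_0,r_1]$.
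\end{thm}

The main case is $k=d$, where the ambient dimension is as small as it can be.

Planar sets of positive density realize all large distances, by theorems of Furstenberg, Katznelson, and Weiss \cite{FKW}, Falconer and Marstrand \cite{FM}, and Bourgain \cite{B86}. Bourgain also proved the pinned version for $k=1$, and the version without a pin for $d\geq k+1$. Huckaba, Lyall, and Magyar \cite{HLM} obtained pinned simplices, with the optimal lower bound for \eqref{eq:averages}, when $d\geq k+2$. They predicted that $d\geq k+1$ should be enough. Theorem~\ref{thm:main} covers that range for $d\geq3$ and goes one dimension lower. Related maximal estimates can be found in \cite{CLM,IPP}.

All of the cited density theorems need a spare dimension, as Kova\v{c} \cite{K22} has emphasized. It allows one vertex to move along a sphere while the others stay fixed, and then the decay of the Fourier transform of that sphere can be used. When $k=d$, any $d-1$ of the vectors $Uz_j$ determine the last one, so no such sphere exists.

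The same argument gives a multilinear form of Jones's spherical ergodic theorem \cite{J93}.

\begin{thm}\label{thm:ergodic}
Assume \eqref{eq:hyp}. Let $(T^u)_{u\in\R^d}$ be a jointly measurable measure-preserving action on a probability space $X$, with invariant $\sigma$-algebra $\mathcal{I}$. For all bounded measurable $f_1,\ldots,f_k$ and almost every $x\in X$,
\[ \lim_{r\to\infty}\int_{\SO(d)}\prod_{j=1}^k f_j(T^{rUz_j}x)\dd U=\prod_{j=1}^k\mathbb{E}(f_j\,|\,\mathcal{I})(x). \]
\end{thm}

Both theorems are deduced from an estimate on a single sphere. For unit vectors $z_1,\ldots,z_d$ and functions $f_j$ on $\Sp^{d-1}$ write
\[ \Lambda(f_1,\ldots,f_d):=\int_{\SO(d)}\prod_{j=1}^d f_j(Uz_j)\dd U . \]

\begin{thm}\label{thm:smoothing}
Let $d\geq3$ and let $z_1,\ldots,z_d\in\Sp^{d-1}$ be linearly independent and not mutually orthogonal. For each $\alpha>0$ there are $C,\sigma>0$ such that
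\[ |\Lambda(f_1,\ldots,f_d)|\leq C\min_{1\leq j\leq d}\|f_j\|_{\Hs^{-\alpha}(\Sp^{d-1})}^{\sigma} \]
for all Borel functions with $|f_j|\leq1$.
\end{thm}

Orthonormal bases must be excluded, because of the frame functions familiar from Gleason's theorem \cite{G57}. Indeed, take $f_j(\omega)=e^{i\lambda\omega_1^2}$ for all $j$. Then $\Lambda=e^{i\lambda}$, although $f_j\to0$ in $\Hs^{-\alpha}$ as $\lambda\to\infty$.

For at most $d-1$ points on $\Sp^{d-1}$, an estimate of this kind underlies the work of Castro-Silva \cite{CS23}, which extends that of DeCorte and Pikhurko \cite{DP16} on pairs. Their results on the existence of extremal sets now carry over to $d$ points, and in particular to triangles on $\Sp^2$.

\begin{cor}\label{cor:extremal}
Let $z_1,\ldots,z_d$ be as in Theorem~\ref{thm:smoothing}. Among the Borel subsets of $\Sp^{d-1}$ that contain no rotated copy of $\{z_1,\ldots,z_d\}$ there is one of largest measure.
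\end{cor}

We do not decide whether Theorem~\ref{thm:main} holds for orthogonal bases, or for triangles in the plane. Our proof shows that $\sup_{1/2\leq r\leq2}|\mathcal{A}_r|$ is small at most points when $f_1$ oscillates rapidly, and this can fail in both situations. For an orthonormal basis take $f_j(y)=e^{i\lambda(|y|^2-1)^2}$ and $r^2=1-|x|^2$. For two unit vectors in $\C$ take $f_1(y)=\overline{f_2(y)}=(y/\overline{y})^n$ and $r=|x|$. In each example the integrand in \eqref{eq:averages} does not depend on $U$.

To prove Theorem~\ref{thm:smoothing} we replace the functions by local plane waves and then estimate a sublevel set involving their frequencies. This strategy is due to Christ \cite{C20} and Christ, Durcik, and Roos \cite{CDR}. Our use of dual functions follows Peluse and Prendiville \cite{PP}. The main new step is the sublevel set estimate, in which the unknowns are measurable vector fields on $\Sp^2$.

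The next section derives Theorems~\ref{thm:main} and \ref{thm:ergodic} and Corollary~\ref{cor:extremal} from Theorem~\ref{thm:smoothing}. Section~\ref{sec:harm} reduces that theorem to the sublevel set estimate, and Section~\ref{sec:sub} proves the estimate.

\subsection{Notation}
Spheres and rotation groups carry their invariant probability measures, and $|E|$ denotes the measure of $E$. We put $e(t):=e^{2\pi it}$. If $\Pi_n$ is the projection onto spherical harmonics of degree $n$, then
\[ \|f\|_{\Hs^{-\alpha}}^2:=\sum_{n\geq0}(1+n)^{-2\alpha}\|\Pi_nf\|_{\Lp^2}^2 . \]
The constants implicit in $\lesssim$ and $O(\cdot)$ depend only on the vectors $z_j$, on $\alpha$, and on fixed cutoff functions.

Sections~\ref{sec:harm} and \ref{sec:sub} involve a parameter $K\geq2$. There $A\lessapprox B$ and $A=O^*(B)$ mean $|A|\leq K^CB$, with $C$ a constant of the same kind. A set is \emph{large} if its measure is $\gtrapprox1$. Whenever we discard an exceptional set whose size is proportional to a parameter $\tau$, we take $\tau=K^{-C}$ with $C$ big enough that half of the set under consideration remains.

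\section{Density and ergodic theory reductions}\label{sec:red}

Fix $\alpha$ sufficiently large in terms of $d$. For a Borel function $f$ on $\R^d$ define
\[ \mathcal{S}_rf(x):=\|f(x+r\omega)\|_{\Hs^{-\alpha}_\omega(\Sp^{d-1})}. \]
If $k<d$, complete $z_1,\ldots,z_k$ to a basis that is not orthogonal and let the additional functions equal $1$. By telescoping and Theorem~\ref{thm:smoothing}, applied to the vectors $z_j/|z_j|$, we get
\begin{equation}\label{eq:pointwise}
|\mathcal{A}_r(f_1,\ldots,f_k)(x)-c_1\cdots c_k|\lesssim\sum_{j=1}^k\big(\mathcal{S}_{r|z_j|}(f_j-c_j)(x)\big)^\sigma
\end{equation}
for all $x$ and $r$, all Borel functions with $|f_j|\leq1$, and all constants with $|c_j|\leq1$. What remains is a linear problem.

\begin{prop}\label{prop:linear}
Let $d\geq3$. For Borel functions $f\in\Lp^2(\R^d)$, $h\in\R^d$, and $R>0$,
\begin{align}
\Big\|\sup_{r>0}\mathcal{S}_rf\Big\|_{\Lp^2}&\lesssim\|f\|_{\Lp^2},\label{eq:max}\\
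\Big\|\sup_{r\geq R}\mathcal{S}_r\big(f(\cdot+h)-f\big)\Big\|_{\Lp^2}&\lesssim(|h|/R)^{1/2}\|f\|_{\Lp^2}.\label{eq:cob}
\end{align}
\end{prop}

\begin{proof}
Since $\Lp^1(\Sp^{d-1})$ embeds in $\Hs^{-\alpha}$, the first bound follows from the $\Lp^2$ boundedness of the spherical maximal operator for $d\geq3$ \cite{S76}. It also allows us to assume in \eqref{eq:cob} that $f$ is a Schwartz function.

Let $g:=f(\cdot+h)-f$ and $H(x,r):=g(x+r\,\cdot)\in\Hs^{-\alpha}$. Stationary phase gives
\[ \|e(r\xi\cdot\omega)\|_{\Hs^{-\alpha}}\lesssim(1+r|\xi|)^{-1},\qquad\|\partial_re(r\xi\cdot\omega)\|_{\Hs^{-\alpha}}\lesssim|\xi|(1+r|\xi|)^{-1}. \]
We also have $|\widehat{g}(\xi)|\lesssim\min\{1,|h||\xi|\}|\widehat{f}(\xi)|$. By Plancherel's theorem, the $\Lp^2_x$ norms of $\|H(x,r)\|$ and $r\|\partial_rH(x,r)\|$ are therefore $O(\min\{1,|h|/r\}\|f\|_{\Lp^2})$ and $O(\|f\|_{\Lp^2})$, respectively. Integrate the inequality
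\[ \sup_{R\leq r\leq2R}\|H\|^2\leq\frac1R\int_R^{2R}\|H\|^2\dd r+2\int_R^{2R}\|H\|\,\|\partial_rH\|\dd r \]
in $x$. The result is $O(|h|R^{-1}\|f\|_{\Lp^2}^2)$, and summation over the scales $2^nR$ gives \eqref{eq:cob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As in \cite{LM18}, we use the fact that $A$ is evenly distributed in cubes where its density is nearly maximal. Rescale so that $1\leq|z_j|\leq C_0$. Put $\delta:=\overline{\delta}(A)$ and let $\eta>0$ be small. Choose $L$ such that
\[ F(x):=L^{-d}\int_{[0,L]^d}\one_A(x+h)\dd h\leq\delta+\eta\quad\text{for all }x, \]
and set $r_0:=L/\eta$.

Given $r_1\geq r_0$, choose a cube $B$ with $|A\cap B|\geq(\delta-\eta)|B|$. Take it so large that the cube $B'$, obtained by moving each face outward by $C_0r_1+L$, satisfies $|B'|\leq(1+\eta)|B|$. Then $\int_{B'}F\geq|A\cap B|\geq(\delta-2\eta)|B'|$. Together with $F\leq\delta+\eta$, this gives $\int_{B'}|F-\delta|^2\leq4\eta|B'|$.

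Let $f$ be the indicator function of $A\cap(B'+[0,L]^d)$. On $B'$ we have
\[ \one_A-\delta=(F-\delta)\one_{B'}-L^{-d}\int_{[0,L]^d}\big(f(\cdot+h)-f\big)\dd h . \]
Applying \eqref{eq:max} to the first term and \eqref{eq:cob} to the second, we obtain
\[ \int_B\sup_{r_0\leq r\leq C_0r_1}\big(\mathcal{S}_r(\one_A-\delta)\big)^2\lesssim(\eta+L/r_0)|B|\lesssim\eta|B|. \]
Hence $\sup_{r_0\leq r\leq C_0r_1}\mathcal{S}_r(\one_A-\delta)\lesssim\eta^{1/4}$ outside a subset of $B$ of measure $\eta^{1/2}|B|$. For small $\eta$ this subset does not cover $A\cap B$. At any remaining point of $A\cap B$, inequality \eqref{eq:pointwise} gives the conclusion with error $O(\eta^{\sigma/4})<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
For $f$ on $X$ put $\mathcal{S}_rf(x):=\|f(T^{r\omega}x)\|_{\Hs^{-\alpha}_\omega}$. Both \eqref{eq:max} and \eqref{eq:cob} hold on $X$, with $f\circ T^h$ in place of $f(\cdot+h)$, by Calder\'on's transference \cite{Cal}. Explicitly, restrict $r$ to a bounded interval and apply the estimates to $u\mapsto f(T^ux)\one_{\{|u|\leq M\}}$. Then integrate in $x$, divide by $M^d$, and let $M\to\infty$.

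By \eqref{eq:cob}, $\mathcal{S}_r(g\circ T^h-g)\to0$ a.e.\ for each $g\in\Lp^2(X)$. These coboundaries span a dense subspace of the orthogonal complement of the invariant functions. So \eqref{eq:max} gives $\mathcal{S}_r(f_j-\mathbb{E}(f_j|\mathcal{I}))\to0$ a.e. We may use versions of $\mathbb{E}(f_j|\mathcal{I})$ that are constant on every orbit, namely upper limits of ball averages of the real and imaginary parts. Now normalize $|f_j|\leq1$ and apply \eqref{eq:pointwise} at the origin to the functions $u\mapsto f_j(T^ux)$, with $c_j=\mathbb{E}(f_j|\mathcal{I})(x)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
Take a maximizing sequence of sets $A_n$ such that $\one_{A_n}$ converges weakly in $\Lp^2$ to some $f$ with values in $[0,1]$. The convergence is strong in $\Hs^{-\alpha}$, so $\Lambda(f,\ldots,f)=0$ by Theorem~\ref{thm:smoothing}. The set $A$ of density points of $\{f>0\}$ satisfies $|A|\geq\int f=\lim|A_n|$ and $\Lambda(\one_A,\ldots,\one_A)=0$. If all the points $U_0z_j$ belonged to $A$, the same would hold for most $U$ near $U_0$, which is impossible.
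\end{proof}

\section{Harmonic analysis reductions}\label{sec:harm}

Until the last proof of this section we take $d=3$ and write $G:=\SO(3)$. For $w\in\R^3$ let $[w]$ be the matrix of the map $v\mapsto w\times v$. Put $X_j:=[z_j]$. The same symbol denotes differentiation along the flow $U\mapsto Ue^{sX_j}$, which preserves the measure on $G$ and fixes $Uz_j$. A \emph{tangent field} is a map $\xi\colon\Sp^2\to\R^3$ with $\xi(p)\cdot p=0$.

The following sublevel set estimate is proved in Section~\ref{sec:sub}.

\begin{prop}\label{prop:sublevel}
Let $z_1,z_2,z_3\in\Sp^2$ be linearly independent and not mutually orthogonal. There is $c_0>0$ with the following property. Let $K\geq2$ and $0<\epsilon\leq1$. Let $\xi_1,\xi_2,\xi_3$ be Borel tangent fields with $|\xi_j|\leq K$, and suppose that $|\xi_{j_0}|\geq1/K$ everywhere for some index $j_0$. If the set $E$ of all $U\in G$ satisfying
\begin{equation}\label{eq:sublevel}
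\Big|\sum_{j=1}^3\xi_j(Uz_j)\cdot U(z_l\times z_j)\Big|\leq\epsilon,\qquad l=1,2,3,
\end{equation}
has measure at least $1/K$, then $K\gtrsim\epsilon^{-c_0}$.
\end{prop}

We need some classical facts about the operator $T_\vartheta$ that averages a function on $\Sp^{d-1}$, $d\geq3$, over the points at angular distance $\vartheta$. If $p$ and $p'$ are at distance $\vartheta$, then $\int g(Up)g'(Up')\dd U=\int g\,T_\vartheta g'$. On harmonics of degree $n$, $T_\vartheta$ is multiplication by a normalized Gegenbauer polynomial in $\cos\vartheta$, which we denote by $q_n(\vartheta)$. It satisfies
\begin{equation}\label{eq:gegenbauer}
|q_n(\vartheta)|\leq1,\qquad|q_n(\vartheta)|\lesssim\big((1+n)\sin\vartheta\big)^{-1/2},\qquad|1-q_n(\vartheta)|\leq n\vartheta .
\end{equation}
See \cite[\S7.32--7.33]{Sz} for the first two bounds. The third is Bernstein's inequality.

Fix an even smooth probability density $\psi$ supported in the unit ball of $\R^3$. For $\lambda\geq1$ define
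\[ M_\lambda f(p):=\int_{\R^3}f(e^{[v]/\lambda}p)\psi(v)\dd v,\qquad P_\lambda:=M_{2\lambda}-M_\lambda . \]
These operators are real and self-adjoint. If $|f|\leq1$, then $M_\lambda f$ has Lipschitz constant $O(\lambda)$.

\begin{lemma}\label{lem:single}
Let $z_1,z_2,z_3$ be as in Proposition~\ref{prop:sublevel}. There is $\gamma>0$ such that $|\Lambda(f_1,f_2,f_3)|\lesssim\lambda^{-\gamma}$ whenever the $f_j$ are $O(1)$, have Lipschitz constants $O(\lambda)$, and $f_{j_0}=P_\lambda g$ for some index $j_0$ and some $g$ with $|g|\leq1$.
\end{lemma}

\begin{proof}
Put $N:=\lambda^{1/20}$ and $\ell:=N/\lambda$. Suppose that $|\Lambda(f_1,f_2,f_3)|\geq1/K$ with $K\geq2$. We must show that $K$ is at least a constant times a fixed power of $N$. Thus we may assume that $N\geq K^C$ for a large constant $C$.

Let $\phi_y(p)$ be a smooth bump function of $|p-y|/\ell$, nonnegative, supported where $|p-y|\leq\ell$, and of integral $1$. For $\xi\perp y$ define
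\[ \phi_{y,\xi}(p):=\phi_y(p)e(\lambda\xi\cdot p),\qquad\mathcal{C}f(y):=\int f\phi_y,\qquad\|f\|_*:=\int\sup_{\xi\perp y}\Big|\int f\phi_{y,\xi}\Big|\dd y . \]

\smallskip
\emph{Step 1: control by local Fourier coefficients.} We claim that
\begin{equation}\label{eq:control}
|\Lambda(g_1,g_2,g_3)|^2\lesssim\|g_j\|_*^{2/3}+O^*(1/N),\qquad j=1,2,3,
\end{equation}
for any functions that are $O(1)$ and have Lipschitz constants $O^*(\lambda)$. By symmetry take $j=1$.

Average along the flow of $X_3$ over a time interval of length $\ell$, and remove $g_3$ by the Cauchy--Schwarz inequality. Since $Ue^{sX_3}=e^{s[Uz_3]}U$, we get
\[ |\Lambda|^2\lesssim\frac1\ell\int_{-\ell}^{\ell}\Big|\int_Gg_1^{s,Uz_3}(Uz_1)\,g_2^{s,Uz_3}(Uz_2)\dd U\Big|\dd s,\qquad g_j^{s,w}(p):=g_j(e^{s[w]}p)\overline{g_j(p)}. \]
Take a partition of unity on $\Sp^2$ by $O(N^4)$ nonnegative functions $\eta_\nu$, with supports of diameter $N^{-2}$ and Lipschitz constants $O(N^2)$. Insert the factors $\eta_\nu(Uz_1)\eta_{\nu'}(Uz_2)$. On the support of such a factor, $Uz_3$ is within $O(N^{-2})$ of a fixed vector $w$. Replacing $Uz_3$ by $w$ in the superscripts costs $O^*(\lambda\ell N^{-2})=O^*(1/N)$ in total.

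Each of the $O(N^8)$ resulting integrals equals $\int\eta_\nu g_1^{s,w}\,T_\vartheta(\eta_{\nu'}g_2^{s,w})$, where $\vartheta$ is the angle between $z_1$ and $z_2$. By \eqref{eq:gegenbauer}, the operator $(I-\mathcal{C})T_\vartheta$ has norm $O(\ell^{1/2})$ on $\Lp^2$. Moreover, $\mathcal{C}(\eta_\nu g_1^{s,w})=\eta_\nu\mathcal{C}g_1^{s,w}+O(N^2\ell)$. So $g_1^{s,w}$ may be replaced by $\mathcal{C}g_1^{s,w}$, with total error $O(N^8\ell^{1/2}+N^{10}\ell)=O(1/N)$. Taking absolute values and restoring $Uz_3$, we arrive at
\begin{equation}\label{eq:afterfreezing}
|\Lambda|^2\lesssim\frac1\ell\int_{-\ell}^{\ell}\int_G\big|\mathcal{C}g_1^{s,Uz_3}(Uz_1)\big|\dd U\dd s+O^*(1/N).
\end{equation}

Fix $y=Uz_1$ and use orthogonal projection onto $y^\perp$ as a chart near $y$. Let $\tilde g$ be $g_1$ in this chart, cut off to the disc of radius $3\ell$, and let $\tilde\phi$ be the density of $\phi_y(p)\dd p$. On the support of $\phi_y$, the rotation $e^{s[Uz_3]}$ is translation by $h:=sU(z_3\times z_1)$ up to $O(\ell^2)$. Hence
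\[ \mathcal{C}g_1^{s,Uz_3}(y)=\Gamma(h)+O^*(\lambda\ell^2),\qquad\Gamma(h):=\int\tilde g(x+h)\overline{\tilde g(x)}\tilde\phi(x)\dd x . \]
We have $|\Gamma|\lesssim1$, and Plancherel's theorem gives $\|\Gamma\|_{\Lp^2}\lesssim\ell\sup_\xi|\int g_1\phi_{y,\xi}|$. Let $s$ and $U$ vary with $y$ fixed. Then $h$ has density $O((\ell|h|)^{-1})$ on $|h|\leq\ell$, and the $\Lp^{3/2}$ norm of this density is $O(\ell^{-2/3})$. By H\"older's inequality, the mean of $|\Gamma(h)|$ is $O(\sup_\xi|\int g_1\phi_{y,\xi}|^{2/3})$. Inserting this in \eqref{eq:afterfreezing} proves \eqref{eq:control}.

\smallskip
\emph{Step 2: passage to plane waves.} We replace $f_1,f_2,f_3$, one at a time, by functions
\begin{equation}\label{eq:waves}
\Phi_j=\int\kappa_j(y)\phi_{y,\xi_j(y)}\dd y,\qquad|\kappa_j|\leq1,\quad|\xi_j|\lessapprox1,\quad|\xi_{j_0}|\gtrapprox1,
\end{equation}
while keeping $|\Lambda|\gtrapprox1$. Here $\xi_j$ is a Borel tangent field. Functions of this form are bounded by $1$ and have Lipschitz constants $O^*(\lambda)$, so \eqref{eq:control} stays available.

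At the $j$th stage, write the form as $\int f_jD$, where $D(p)$ is the average of the product of the other two functions over all $U$ with $Uz_j=p$. The function $D$ is $O(1)$ and has Lipschitz constant $O^*(\lambda)$. Let $P:=P_\lambda$ if $j=j_0$, and let $P$ be the identity otherwise. Since $f_j$ is the image of an $O(1)$ function under $P$, we have $\|PD\|_{\Lp^2}\gtrapprox1$. Putting $P^2\overline{D}$ in place of $f_j$ gives the form the value $\|PD\|_{\Lp^2}^2$. By \eqref{eq:control}, it follows that $\|P^2D\|_*\gtrapprox1$.

Thus for a large set of $y$ we can choose $\xi=\xi_j(y)$, measurably, with $|\int P^2D\,\phi_{y,\xi}|\gtrapprox1$. Integration by parts in the chart bounds this integral by $O^*(1/|\xi|)$, so $|\xi|\lessapprox1$. For such $\xi$, Taylor expansion shows that
\[ \|P_\lambda\phi_{y,\xi}-m\phi_{y,\xi}\|_{\Lp^1}\lessapprox1/N,\qquad m:=\int\Big(e\big(\tfrac12\xi\cdot(v\times y)\big)-e\big(\xi\cdot(v\times y)\big)\Big)\psi(v)\dd v, \]
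and $|m|\lesssim\min\{1,|\xi|\}$. We conclude that $|\int D\phi_{y,\xi}|\gtrapprox1$ in all cases, and that $|\xi|\gtrapprox1$ if $j=j_0$. For these $y$, choose a unimodular $\kappa_j(y)$ making $\kappa_j(y)\int D\phi_{y,\xi}$ positive. For other $y$, let $\kappa_j(y)=0$ and let $\xi_j(y)$ be a unit vector. Then $\int\Phi_jD\gtrapprox1$, as required.

\smallskip
\emph{Step 3: the sublevel set.} For $y=(y_1,y_2,y_3)$ put
\[ B_y(U):=\prod_{j=1}^3\phi_{y_j}(Uz_j),\qquad\Theta_y(U):=\sum_{j=1}^3\xi_j(y_j)\cdot Uz_j . \]
By Step 2,
\[ \int\Big|\int_GB_y\,e(\lambda\Theta_y)\dd U\Big|\dd y\gtrapprox1 . \]
The support of $B_y$ has diameter $O(\ell)$, and the second derivatives of $\Theta_y$ are $O^*(1)$. If $|X_l\Theta_y|>2N^{-1/2}$ at one point of the support, then $|X_l\Theta_y|\geq N^{-1/2}$ on all of it. Integration by parts then bounds the inner integral by
\[ O^*\Big(\lambda^{-1}\int_G\big(N^{1/2}|X_lB_y|+NB_y\big)\dd U\Big). \]
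Since $\int B_y\dd y=1$ and $\int|X_lB_y|\dd y\lesssim1/\ell$, all such $y$ together contribute $O^*(N^{-1/2})$.

Therefore the event that $|X_l\Theta_y(U)|\leq2N^{-1/2}$ for $l=1,2,3$ has probability $\gtrapprox1$ under $B_y(U)\dd y\dd U$. The measure $\phi_{y_j}(p)\dd y_j$ is at most a constant times the law of $V_jp$, where $V_j$ is uniform in a ball of radius $O(\ell)$ about the identity of $G$. Hence we can fix $V_1,V_2,V_3$ in that ball so that the event holds, with $y_j=V_jUz_j$, for a large set of $U$. On this set the tangent fields $p\mapsto V_j^{-1}\xi_j(V_jp)$ satisfy \eqref{eq:sublevel} with $\epsilon=3N^{-1/2}$. Proposition~\ref{prop:sublevel}, with a power of $K$ in place of $K$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
First let $d=3$. The difference
\[ \Lambda(M_{2\lambda}f_1,M_{2\lambda}f_2,M_{2\lambda}f_3)-\Lambda(M_\lambda f_1,M_\lambda f_2,M_\lambda f_3) \]
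is a sum of three terms covered by Lemma~\ref{lem:single}. Summing over the scales $2^n\lambda$, and using $M_\lambda f\to f$ in $\Lp^3$, we obtain
\begin{equation}\label{eq:dthree}
|\Lambda(f_1,f_2,f_3)|\lesssim\lambda^{-\gamma}+\min_j\|M_\lambda f_j\|_{\Lp^2}\qquad(\lambda\geq1).
\end{equation}

Now let $d\geq3$. By symmetry it suffices to bound $\Lambda$ in terms of $f_1$. The basis $n_1,\ldots,n_d$ dual to $z_1,\ldots,z_d$ is not orthogonal. After relabelling the indices $2,\ldots,d$, we may assume that $n_1,n_2,n_3$ are not mutually orthogonal. Their span $W$ is the orthogonal complement of $z_4,\ldots,z_d$. For $j\leq3$ write $z_j=z_j'+z_j''$ with $z_j'\in W$ and $z_j''\perp W$. Then $z_1',z_2',z_3'$ is the basis of $W$ dual to $n_1,n_2,n_3$, so it is not orthogonal.

In the integral defining $\Lambda$, replace $U$ by $UV$ and average over $V\in\SO(W)$. For each $U$, apply \eqref{eq:dthree} to the functions $g_j^U(\omega):=f_j(U(z_j''+|z_j'|\omega))$ on the unit sphere of $W$. This gives
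\[ |\Lambda(f_1,\ldots,f_d)|\lesssim\lambda^{-\gamma}+\Big(\int_{\SO(d)}\|M_\lambda g_1^U\|_{\Lp^2}^2\dd U\Big)^{1/2}. \]
Expand the square and integrate in $U$ first. The result is an average of $\langle T_\vartheta f_1,f_1\rangle$, where $\vartheta$ is the angle between $z_1''+|z_1'|e^{[v]/\lambda}\omega$ and $z_1''+|z_1'|e^{[v']/\lambda}\omega$. The law of $e^{[v]/\lambda}\omega$ has density $O(\lambda^2)$, and $\vartheta\leq2$. So the mean of $(\sin\vartheta)^{-1/2}$ is $O(\lambda^{1/2})$. By \eqref{eq:gegenbauer},
\[ |\Lambda(f_1,\ldots,f_d)|\lesssim\lambda^{-\gamma}+\lambda^{1/4}\|f_1\|_{\Hs^{-1/4}}. \]
Optimizing in $\lambda$ proves the theorem for $\alpha\leq1/4$. For larger $\alpha$, use $\|f_1\|_{\Hs^{-1/4}}\leq\|f_1\|_{\Hs^{-\alpha}}^{1/(4\alpha)}$, which holds because $\|f_1\|_{\Lp^2}\leq1$.
\end{proof}

\section{The sublevel set estimate}\label{sec:sub}

It remains to prove Proposition~\ref{prop:sublevel}. We will show that $\xi_1$ is close to a smooth field on a large set, and then differentiate the inequalities \eqref{eq:sublevel}. Put $R:=\epsilon^{1/4}$. Our goal is the bound
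\begin{equation}\label{eq:goal}
1\lessapprox R^{1/27},
\end{equation}
which implies the proposition. We may assume that $R\leq K^{-C}$ for a large constant $C$.

The cross products $z_j\times z_l$ are multiples of the dual basis vectors, so they are not mutually orthogonal. Relabel so that
\[ a:=z_2\times z_1\quad\text{and}\quad b:=z_3\times z_1 \]
are not orthogonal. Identify $z_1^\perp$ with $\C$ in such a way that $e^{\varphi X_1}$ acts as multiplication by $e^{i\varphi}$. Then $\mu:=b/a$ is neither real nor purely imaginary. We say that $U$ lies \emph{over} the point $Uz_1$. The rotations over a given point form a circle, called its \emph{fiber}. For $F\subseteq G$ and $S\subseteq\Sp^2$, let $F_S$ be the part of $F$ over $S$.

The cases $l=3$ and $l=2$ of \eqref{eq:sublevel} say that, for $U\in E$,
\begin{equation}\label{eq:two}
\begin{aligned}
\xi_1(Uz_1)\cdot Ub&=\xi_2(Uz_2)\cdot U(z_2\times z_3)+O(\epsilon),\\
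\xi_1(Uz_1)\cdot Ua&=\xi_3(Uz_3)\cdot U(z_3\times z_2)+O(\epsilon).
\end{aligned}
\end{equation}
Along the flow of $X_2$, the main term on the right of the first line is a combination of $\cos s$ and $\sin s$. Define $\rho(U):=\xi_2(Uz_2)\cdot U(z_2\times(z_2\times z_3))$. If both $V$ and $U=Ve^{sX_2}$ belong to $E$, then
\begin{equation}\label{eq:linked}
\xi_1(Uz_1)\cdot Ub=\big(\xi_1(Vz_1)\cdot Vb\big)\cos s+\rho(V)\sin s+O(\epsilon).
\end{equation}
Analogous relations hold for all permutations of the indices.

\subsection{Four lemmas}
The first lemma lets us recover $\xi_1$ from data on two fibers.

\begin{lemma}\label{lem:base}
Let $Q$ be a spherical cap of radius $r\leq|a|/10$, and let $F\subseteq G_Q$ satisfy $|F|\gtrapprox r^2$. There are points $p^1,p^2\in Q$, a cap $D$ of radius $\gtrapprox r$, a set $S\subseteq D$, and smooth maps $U_l,V_l\colon2D\to G$ and $s_l\colon2D\to\R$, $l=1,2$, with the following properties.
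\begin{enumerate}
\item $U_l(p)$ lies over $p$, $V_l(p)$ lies over $p^l$, and $U_l=V_le^{s_lX_2}$ with $r\lessapprox s_l\lesssim r$.
\item For each fixed $m$, the derivatives of order $m$ of these maps are $O^*(r^{-m})$. Also $|U_1b\times U_2b|\gtrapprox1$ on $2D$.
\item $U_l(p),V_l(p)\in F$ for $p\in S$, and both $|S|$ and $|F_S|$ are $\gtrapprox r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the fibers that meet $F$ in measure less than $\tau$. The points $Uz_2$, $U\in F$, lie in a neighborhood of a circle that has area $O(r)$. By the Cauchy--Schwarz inequality, the pairs $(U,s)\in F\times(-\pi,\pi]$ with $Ue^{-sX_2}\in F$ have measure $\gtrsim|F|^2/r\gtrapprox r^3$. The points $p=Uz_1$ and $p'=Ue^{-sX_2}z_1$ satisfy $|p-p'|=2|a||\sin(s/2)|$, so $|s|\lesssim r$. By symmetry we may keep only the pairs with $s>0$, and we discard those with $s\leq\tau r$.

The pair $(p,p')$ determines $s$ and $U$ smoothly, with derivatives of order $m$ bounded by $O(|p-p'|^{-m})$. For fixed $p$, the parameter $s$ and the position of $U$ in its fiber serve as polar coordinates for $p'$, with Jacobian comparable to $s$. So the resulting pairs $(p,p')\in Q^2$ have measure $\gtrapprox r^4$. By another application of the Cauchy--Schwarz inequality, the triples $(p,p^1,p^2)$ for which both $(p,p^l)$ arise in this way have measure $\gtrapprox r^6$.

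In the same polar coordinates, the triples with $|U_1b\times U_2b|\leq\tau$ are seen to have measure $O(\tau r^6)$, and we discard them. Fix $p^1,p^2$ so that the remaining points $p$ have measure $\gtrapprox r^2$. Finally, cover $Q$ by caps of radius $K^{-C}r$ and let $D$ be the one containing the largest part $S$ of these points. If $C$ is large, the bounds in (1) and (2) persist on $2D$. The bound for $|F_S|$ follows from the first sentence of the proof.
\end{proof}

\begin{lemma}\label{lem:three}
Fix a real number $c\neq0$. Let $\Sigma$ be a large subset of one quadrant of $\R^2$, on which $1\lessapprox|u|,|v|\lesssim1$. Let $m$ and $n$ be real functions. Suppose that
\[ (1+cv/u)\,n(v)-m(u) \]
changes by $O^*(R)$ between any two points $(u,v)$ of $\Sigma$ with the same ratio $v/u$. Then there are constants $m_0,n_0$ such that $m(u)=m_0+O^*(R)$ and $n(v)=n_0+O^*(R)$ on a large subset of $\Sigma$.
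\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality in polar coordinates, the set $\Sigma'$ of triples $(u,v,\kappa)$ with $(u,v),(\kappa u,\kappa v)\in\Sigma$ is large. Write $m_\kappa(u):=m(\kappa u)-m(u)$ and $n_\kappa(v):=n(\kappa v)-n(v)$. On $\Sigma'$ we have
\begin{equation}\label{eq:differenced}
(1+cv/u)\,n_\kappa(v)=m_\kappa(u)+O^*(R).
\end{equation}
The quadruples $(u,v,v',\kappa)$ with $(u,v,\kappa),(u,v',\kappa)\in\Sigma'$ also form a large set. We keep those for which $|v-v'|\gtrapprox1$ and the triple $(v,v',\kappa)$ occurs with a large set of $u$. For these,
\[ \big(n_\kappa(v)-n_\kappa(v')\big)+\frac cu\big(v\,n_\kappa(v)-v'n_\kappa(v')\big)=O^*(R). \]
Two well separated values of $u$ show that both brackets are $O^*(R)$. Hence $(v-v')n_\kappa(v)=O^*(R)$. By \eqref{eq:differenced}, both $n_\kappa(v)$ and $m_\kappa(u)$ are $O^*(R)$ on a large subset of $\Sigma'$.

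By Fubini's theorem we can fix the value of $\kappa u$, obtaining a large subset of $\Sigma$ on which $m(u)=m_0+O^*(R)$. Repeat the argument with this subset, now fixing $\kappa v$.
\end{proof}

\begin{lemma}\label{lem:derivatives}
Fix $m\geq1$ and let $0<\eta\leq1$. Let $g$ be a function on a circle or on $G$ whose derivatives up to order $m+1$ are $O^*(1)$. Suppose that $g=O^*(\eta)$ on a large set $Z$. Then on at least half of $Z$ all derivatives of $g$ up to order $m$ are $O^*(\eta^{1/(m+1)})$.
\end{lemma}

\begin{proof}
In finitely many charts, divide the domain into cubes of side comparable to $t:=\eta^{1/(m+1)}$. Discard the cubes in which $Z$ has density less than $\tau$. In any other cube, the Taylor polynomial of $g$ of degree $m$ is $O^*(\eta)$ on $Z$. The Remez inequality \cite{BG} says that if a polynomial of degree $m$ is bounded by $1$ on a subset of a cube of relative measure $\tau$, then it is $O(\tau^{-m})$ on the cube. So the Taylor polynomial is $O^*(\eta)$ on the whole cube, and its derivatives of order $j\leq m$ are $O^*(\eta t^{-j})=O^*(t)$. The same bound holds for the derivatives of the Taylor remainder.
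\end{proof}

The last lemma shows that the system \eqref{eq:two} has no nonzero smooth solutions.

\begin{lemma}\label{lem:algebra}
For a smooth tangent field $\Psi$ define functions on $G$ by
\[ \mathcal{R}:=(X_2^2+1)\big(\Psi(Uz_1)\cdot Ub\big),\qquad\widetilde{\mathcal{R}}:=(X_3^2+1)\big(\Psi(Uz_1)\cdot Ua\big). \]
Then $|\Psi(Uz_1)|$ is at most a constant times the largest derivative of order at most $8$ of $\mathcal{R}$ or $\widetilde{\mathcal{R}}$ at $U$.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2$ be the derivatives along the flows $U\mapsto Ue^{s[w]}$, for the unit vectors $w=1$ and $w=i$ of $z_1^\perp$. Put $L:=\frac12(Y_1-iY_2)$. Then
\[ [X_1,L]=iL,\qquad[L,\overline{L}]=\tfrac i2X_1,\qquad X_2=(z_1\cdot z_2)X_1+iaL-i\overline{a}\,\overline{L}. \]
Say that a function $g$ has \emph{weight} $n$ if $X_1g=ing$. The operator $L$ raises weights by one, and $\overline{L}$ lowers them by one. The function $\zeta(U):=U^{-1}\Psi(Uz_1)\in\C$ has weight $-1$, and
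\[ 2\,\Psi(Uz_1)\cdot Ub=\overline{b}\zeta+b\overline{\zeta}. \]
So $\mathcal{R}$ is a sum of functions of weights $-3,\ldots,3$. Each of them is obtained from $\mathcal{R}$ by applying a polynomial of degree $6$ in $X_1$.

Put $\mathcal{D}:=L\overline{L}+\overline{L}L+1$. Using $1-(z_1\cdot z_2)^2=|a|^2$, we find that the component of $2\mathcal{R}$ of weight $-1$ is
\[ |a|^2\,\overline{b}\,\Big(\mathcal{D}\zeta-\frac{\mu}{\overline{\mu}}\,\overline{L^2\zeta}\Big). \]
The corresponding component of $2\widetilde{\mathcal{R}}$ is obtained by exchanging $a$ and $b$, which replaces $\mu$ by $1/\mu$. Since $\mu^2\neq\overline{\mu}^2$, both $\mathcal{D}\zeta$ and $\overline{L^2\zeta}$ are linear combinations of these two components.

Finally, the commutation relations give
\[ \mathcal{D}\zeta=2\overline{L}L\zeta+\tfrac32\zeta,\qquad L\mathcal{D}\zeta=2\overline{L}L^2\zeta+\tfrac32L\zeta . \]
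Eliminating $L\zeta$ yields $\frac32\zeta=\mathcal{D}\zeta-\frac43\overline{L}L(\mathcal{D}\zeta)+\frac83\overline{L}^2(L^2\zeta)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sublevel}}

\emph{Step 1: H\"older continuity.} We find a large set $E_1\subseteq E$ such that, for $U,U'\in E_1$ and $j=1,2,3$,
\begin{equation}\label{eq:holder}
|Uz_j-U'z_j|\leq R^2\quad\Longrightarrow\quad|\xi_j(Uz_j)-\xi_j(U'z_j)|\lessapprox R .
\end{equation}

Consider $j=1$. Choose caps of radius $R$, at distance at least $R$ from each other, such that a fixed proportion of $E$ lies over their union. Discard the caps $Q$ with $|E_Q|<\tau R^2$, and apply Lemma~\ref{lem:base} to each remaining $E_Q$. For $p\in S$, relation \eqref{eq:linked} gives
\[ \xi_1(p)\cdot U_l(p)b=\xi_1(p^l)\cdot V_l(p)b+O^*(R),\qquad l=1,2. \]
The vectors $U_l(p)b$ form a basis of $p^\perp$, with determinant $\gtrapprox1$. Solving the system, we see that $\xi_1$ agrees on $S$, up to $O^*(R)$, with a function whose Lipschitz constant on $D$ is $O^*(1/R)$. The union of the sets $E_S$ is large and satisfies \eqref{eq:holder} for $j=1$. This argument did not use $a\cdot b\neq0$, so we can repeat it for $j=2$ and $j=3$.

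\smallskip
\emph{Step 2: smoothness of $\rho$ along fibers.} We claim the following.
\begin{quote}
Every large set $F\subseteq E_1$ meets some fiber in a set of measure $\gtrapprox1$ on which $\rho=T+O^*(R)$. Here $T$ is a trigonometric polynomial on that fiber, of degree at most $2$ and with coefficients $O^*(1)$.
\end{quote}

Set $r:=R^3$, so that $\epsilon=rR$, and put $\beta(U):=\rho(U)-\xi_1(Uz_1)\cdot U(z_2\times b)$. Suppose that $V$ and $U=Ve^{sX_2}$ are in $E_1$, with $|s|\lesssim r$. Expanding \eqref{eq:linked} in $s$ and using \eqref{eq:holder}, we get
\begin{equation}\label{eq:slope}
\big(\xi_1(Uz_1)-\xi_1(Vz_1)\big)\cdot Vb=s\beta(V)+O^*(rR),\qquad Uz_1-Vz_1=sVa+O(r^2).
\end{equation}
The same holds along the flow of $X_3$, with $a$ and $b$ exchanged and with an analogous function $\tilde\beta$. By \eqref{eq:holder}, both $\beta$ and $\tilde\beta$ change by $O^*(R)$ between points of $E_1$ at distance at most $R^2$. On each fiber, $\rho-\beta$ is a trigonometric polynomial of degree at most $1$ with coefficients $O^*(1)$. So it suffices to prove the claim for $\beta$.

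Discard the fibers that meet $F$ in measure less than $\tau$. Choose a ball $B\subseteq G$ of radius $r$, centered at some $U_0\in F$, with $|F\cap B|\gtrapprox r^3$. Put $\beta_0:=\beta(U_0)$ and $\tilde\beta_0:=\tilde\beta(U_0)$. Let $Q$ be the cap of radius $O(r)$ over which $B$ lies.

We first construct coordinates on $Q$. Expand $U_0^{-1}Uz_j$ in the basis formed by $z_j$ and the two vectors $z_l\times z_j$, $l\neq j$. Let $x_{jl}(U)$ be the coefficient of $z_l\times z_j$. For $U=U_0\exp(\sum_lt_lX_l)$ we have $x_{jl}=t_l+O(|t|^2)$. Thus $(x_{12},x_{13})$ are local coordinates of $Uz_1$, and adjoining either $x_{21}$ or $x_{31}$ gives local coordinates on $G$.

A set of points $p\in Q$ of measure $\gtrapprox r^2$ has fibers meeting $F\cap B$ in measure $\gtrapprox r$. By Fubini's theorem, there are numbers $t',t''=O(r)$ and a set $S_1\subseteq Q$ with $|S_1|\gtrapprox r^2$ and the following property. If $U_p'$ and $U_p''$ are the rotations near $U_0$ over $p$ with $x_{21}=t'$ and $x_{31}=t''$, respectively, then $U_p',U_p''\in F\cap B$ for $p\in S_1$. Define
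\[ u(p):=x_{32}(U_p''),\qquad v(p):=x_{23}(U_p'). \]
These are coordinates on $Q$. They differ from $(x_{12},x_{13})$ by $O(r^2)$, and their derivatives differ by $O(r)$.

If $p,\tilde p\in S_1$ have the same coordinate $v$, then $U_p'z_2=U_{\tilde p}'z_2$. So \eqref{eq:slope} applies to these two rotations, with $s=u(\tilde p)-u(p)+O(r^2)$. It shows that $\xi_1(p)\cdot U_0b-\beta_0u(p)$ depends on $S_1$ only on $v(p)$, up to $O^*(rR)$. There is a symmetric statement for $U_p''$.

Apply Lemma~\ref{lem:base} to $F_{S_1}$. We get a point $p^1\in S_1$, a set $S\subseteq S_1$, and maps $V=V_1(p)$ and $s=s_1(p)$. Translate the coordinates $(u,v)$ so that they vanish at $p^1$, and write $Z:=\xi_1(p)-\xi_1(p^1)$. By the previous paragraph there are functions $w,\tilde w$ such that, on $S$,
\begin{equation}\label{eq:box}
Z\cdot U_0b=\beta_0u+w(v)+O^*(rR),\qquad Z\cdot U_0a=\tilde\beta_0v+\tilde w(u)+O^*(rR).
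\end{equation}

Write $V=U_{p^1}'e^{\varphi X_1}$ and $\theta:=e^{i\varphi}$, so that $Va=U_0(\theta a)+O(r)$ and $Vb=U_0(\theta b)+O(r)$. Comparing the second formula in \eqref{eq:slope} with $U_0^{-1}(p-p^1)=ua+vb+O(r^2)$ gives
\begin{equation}\label{eq:theta}
s\theta=u+\mu v+O(r^2).
\end{equation}
Put $c:=2\operatorname{Re}\mu$, which is nonzero. Since $\mu^2=c\mu-|\mu|^2$, we have $s\theta b=(u+cv)b-|\mu|^2va+O(r^2)$. Multiply the first formula in \eqref{eq:slope} by $s$, and use \eqref{eq:box} and $Z=O^*(R)$. This gives
\[ (u+cv)\big(\beta_0u+w(v)\big)-|\mu|^2v\big(\tilde\beta_0v+\tilde w(u)\big)=|u+\mu v|^2\beta(V)+O^*(r^2R). \]
Shrink $S$ so that $u$ and $v$ have fixed signs and $|u|,|v|\gtrapprox r$. Divide by $uv$ and set $t:=v/u$, $n(v):=w(v)/v$, and $m(u):=|\mu|^2\tilde w(u)/u$. We obtain
\begin{equation}\label{eq:threeterm}
(1+ct)n(v)-m(u)=\frac{|1+\mu t|^2\beta(V)-\beta_0(1+ct)+\tilde\beta_0|\mu|^2t^2}{t}+O^*(R).
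\end{equation}

By \eqref{eq:theta}, $\theta=\pm(1+\mu t)/|1+\mu t|+O^*(r)$ with a fixed sign. So $t$ determines $V$ up to $O^*(r)$, and hence determines the right side of \eqref{eq:threeterm} up to $O^*(R)$. Lemma~\ref{lem:three}, applied in the variables $(u/r,v/r)$, lets us replace $m$ and $n$ by constants on a subset of $S$ of measure $\gtrapprox r^2$. On that subset,
\[ \beta(V)=\frac{q(t)}{|1+\mu t|^2}+O^*(R) \]
for a polynomial $q$ of degree at most $2$. Here $\beta(V)$ and $t$ are $O^*(1)$, and $t$ ranges over a large set, so the coefficients of $q$ are $O^*(1)$. Since $1,\mu$ is a real basis of $\C$, the fraction is a quadratic form in $\theta$, up to $O^*(r)$. Finally, $(V,s)$ are polar coordinates for $p$ about $p^1$, so $V$ ranges over a subset of the fiber of measure $\gtrapprox1$. This proves the claim.

Call a point $p$ \emph{regular} if its fiber meets $E_1$ as described in the claim, with the constants that the claim provides for sets of measure at least $|E_1|/2$. Less than half of $E_1$ lies over irregular points, since otherwise we could apply the claim to that part. Consequently, there is a large set $E_2\subseteq E_1$ on which
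\begin{equation}\label{eq:rhosmooth}
\rho(V)=T_{Vz_1}(V)+O^*(R),
\end{equation}
where each $T_p$ is a polynomial as in the claim. Restricting to a countable dense family of polynomials makes these choices measurable.

\smallskip
\emph{Step 3: smoothness of $\xi_1$.} Apply Lemma~\ref{lem:base} to the part of $E_2$ over a suitable cap of radius $|a|/10$. For $p\in S$, relations \eqref{eq:linked} and \eqref{eq:rhosmooth} give
\[ \xi_1(p)\cdot U_lb=\big(\xi_1(p^l)\cdot V_lb\big)\cos s_l+T_{p^l}(V_l)\sin s_l+O^*(R),\qquad l=1,2. \]
The main terms on the right are smooth functions of $p\in2D$. Solve this system, and multiply the solution by a smooth cutoff that equals $1$ on $D$ and is supported in $2D$. We obtain a smooth tangent field $\Psi$, with derivatives of each fixed order $O^*(1)$, such that
\[ \xi_1(Uz_1)=\Psi(Uz_1)+O^*(R)\quad\text{on the large set }E_3:=(E_2)_S . \]

\smallskip
\emph{Step 4: conclusion.} By \eqref{eq:two}, the function
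\[ g(U):=\Psi(Uz_1)\cdot Ub-\xi_2(Uz_2)\cdot U(z_2\times z_3) \]
is $O^*(R)$ on $E_3$. It is smooth along each orbit of $X_2$, and $(X_2^2+1)g=\mathcal{R}$ in the notation of Lemma~\ref{lem:algebra}. Apply Lemma~\ref{lem:derivatives} with $m=2$ on every orbit that meets $E_3$ in measure at least $\tau$. It follows that $\mathcal{R}=O^*(R^{1/3})$ on a large subset of $E_3$. In the same way, $\widetilde{\mathcal{R}}=O^*(R^{1/3})$ on a large subset of this subset.

Now apply Lemma~\ref{lem:derivatives} on $G$ with $m=8$, first to $\mathcal{R}$ and then to $\widetilde{\mathcal{R}}$. Together with Lemma~\ref{lem:algebra}, this gives a large set $E_4\subseteq E_3$ on which
\[ |\xi_1(Uz_1)|\lessapprox R^{1/27}. \]
If $j_0=1$, this is \eqref{eq:goal}. If $j_0=2$, then \eqref{eq:two} gives $\xi_2(Uz_2)\cdot U(z_2\times z_3)=O^*(R^{1/27})$ on $E_4$. Along each orbit of $X_2$, the left side is a sinusoid of amplitude $\gtrsim1/K$. Hence $|E_4|\lessapprox R^{1/27}$, which is again \eqref{eq:goal}. The case $j_0=3$ is symmetric.

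This establishes Proposition~\ref{prop:sublevel}, and with it Theorems~\ref{thm:main}--\ref{thm:smoothing}.\qed

\end{document}
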